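\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\ma}{\mathcal{A}}
\newcommand{\mz}{\mathcal{Z}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\Ent}{\mathrm{Ent}}

\title{Dimension drop for Bernoulli convolutions with a quartic Salem parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract}.

The Bernoulli convolution $\nu_\beta$ is the law of the random series
\[
\sum_{j\ge 1}\pm\beta^{-j},\qquad 1<\beta<2 .
\]
Its dimension is less than one when $\beta$ is a Pisot number, and Salem numbers have long been the main candidates for further exceptions. We prove that $\dim\nu_\beta<1$ when $\beta$ is a Salem number of degree four. The same holds for arbitrary integer digits and arbitrary weights. More generally, the Garsia entropy is strictly smaller than the logarithm of the Mahler measure for every algebraic integer, other than a root of unity, with exactly two conjugates on the unit circle. The proof builds large Fourier coefficients by repeatedly joining two copies of a frequency across a barrier, and then uses supermultiplicativity to pass from one finite level to the dimension.

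\section{Introduction and statement of results}

Let $\beta$ be a real or complex number with $|\beta|>1$. Let $\ma\subset\bbz$ be a finite set with at least two elements, and let $\mathbf{p}=(p_a)_{a\in\ma}$ be a probability vector with positive entries. Take independent digits $X_1,X_2,\ldots$ with law $\mathbf p$, and denote by $\mu$ the law of
\[
\sum_{j=1}^\infty X_j\beta^{-j}.
\]
The local dimension $\lim_{r\to0}\log\mu(B(x,r))/\log r$ of this self-similar measure exists and is constant $\mu$-almost everywhere \cite{fenghu}. We write $\dim\mu$ for its value. The choice $\ma=\{-1,1\}$, $\mathbf p=(1/2,1/2)$, $1<\beta<2$ gives the Bernoulli convolution $\nu_\beta$.

A basic problem is to decide for which $\beta$ one has $\dim\nu_\beta<1$; see \cite{sixty} for the history. If $\beta$ is a Pisot number, then $\nu_\beta$ is singular \cite{erdos} and has dimension less than one \cite{garsia63}. In the other direction, $\nu_\beta$ is absolutely continuous for almost every $\beta$ \cite{solomyak}, and has dimension one for every transcendental $\beta$ \cite{varju}.

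For algebraic $\beta$ the problem is one about entropy. Put
\[
S_N=\sum_{j=1}^N X_j\beta^{-j},\qquad H_N=H(S_N),\qquad h=\inf_N\frac{H_N}{N},
\]
where $H$ is Shannon entropy. The number $h$ is the Garsia entropy. It follows from Hochman's work \cite{hochman} that $\dim\nu_\beta=\min\{1,h/\log\beta\}$; see also \cite{afkp}. The recent solutions of the exact overlaps conjecture \cite{kk}, \cite{openai} go far beyond algebraic parameters, but they do not evaluate $h$ when exact overlaps are present. Breuillard and Varj\'u \cite{bv} showed that $h\le\log M$, where $M$ is the Mahler measure of $\beta$. They also showed that, for Bernoulli convolutions with $M<2$, the inequality is strict provided that \emph{no conjugate of $\beta$ lies on the unit circle}.

A Salem number is a real algebraic integer $\beta>1$ whose other conjugates lie in the closed unit disc, with at least one on its boundary. For such a number $M=\beta$. So $\dim\nu_\beta<1$ is exactly the strict inequality, in the case which the theorem of Breuillard and Varj\'u leaves out. Several facts have suggested that Salem parameters are exceptional. The Fourier transform of $\nu_\beta$ has no power decay \cite[Lemma 5.2]{sixty}. For the Salem roots of $x^n-x^{n-1}-\cdots-x+1$, there is no density in $L^{3+\varepsilon}$ once $n$ is large \cite{fengwang}, and the local dimensions fill a nontrivial interval \cite{feng}. All of this is compatible with dimension one. Our main result settles the question in degree four.

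\begin{theorem}\label{theo:salem}
Let $\beta$ be a Salem number of degree four. Then $\dim\mu<1$, for every digit set $\ma\subset\bbz$ and every $\mathbf p$. In particular, $\dim\nu_\beta<1$ for the roots
\[
\beta=1.72208\ldots\ \textrm{ of }\ x^4-x^3-x^2-x+1,\qquad
\beta=1.88320\ldots\ \textrm{ of }\ x^4-2x^3+x^2-2x+1.
\]
\end{theorem}

Thus the Pisot numbers are not the only parameters at which the dimension of a Bernoulli convolution drops. Theorem \ref{theo:salem} is a consequence of the following statement about entropy.

\begin{theorem}\label{theo:entropy}
Let $\beta$ be an algebraic integer, not a root of unity, with exactly two conjugates on the unit circle. Then $h<\log M$, for every $\ma\subset\bbz$ and every $\mathbf p$.
\end{theorem}

We need some notation to state the two ingredients of the proof. An algebraic integer with a conjugate on the unit circle is a unit. From now on $\beta$ is an algebraic unit which is not a root of unity; in particular $\beta^{-1}\in\bbz[\beta]$. Divide the embeddings $\sigma:\mathbb Q(\beta)\to\mathbb C$ into three sets $\Sigma_+,\Sigma_0,\Sigma_-$, according as $|\sigma(\beta)|$ is greater than, equal to, or less than $1$. Let
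\[
\begin{array}{lcl}
s&=&\#\Sigma_0;\\
\rho&=&\max\big(\{|\sigma(\beta)|^{-1}:\sigma\in\Sigma_+\}\cup\{|\sigma(\beta)|:\sigma\in\Sigma_-\}\big)<1;\\
V&=&\{v\in\mathbb C^{\Sigma_+}: v_{\overline\sigma}=\overline{v_\sigma}\ \textrm{ for all }\sigma\};\\
\iota(u)&=&(\sigma(u))_{\sigma\in\Sigma_+}\in V\quad\textrm{for }u\in\mathbb Q(\beta);\\
A&=&\textrm{coordinatewise multiplication by }\iota(\beta)\textrm{ on }V;\\
e(t)&=&\exp(2\pi it);\\
\|t\|&=&\textrm{distance from }t\in\bbr\textrm{ to }\bbz.
\end{array}
\]
We give the real vector space $V$ the maximum norm $|\cdot|$ and the real nondegenerate pairing $\langle v,y\rangle=\sum_\sigma v_\sigma y_\sigma$. Then $A$ is symmetric for this pairing, $|A^{-1}v|\le\rho|v|$, and $|\det A|=M$. Finally, set
\[
X=\sum_{j=1}^\infty X_j\,\iota(\beta^{-j})\in V,\qquad F(v)=\bbe\, e(\langle v,X\rangle).
\]
For a Salem number, $V=\bbr$, $A$ is multiplication by $\beta$, and $F$ is the Fourier transform of $\mu$. The reader may keep this case in mind throughout.

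The first ingredient holds for any value of $s$.

\begin{proposition}\label{prop:inequality}
For each $R\ge1$ there are $c,C>0$ such that, for all $N\ge1$ and all $v\in V$ with $R^{-1}\le|v|\le R$,
\[
H_N\le N\log M+s\log N+C-c\sum_{k=0}^N|F(A^kv)|^2 .
\]
\end{proposition}

The second one is where the hypothesis $s=2$ enters.

\begin{theorem}\label{theo:fourier}
Suppose that $s=2$. There are $R,C\ge 1$ such that, for infinitely many $N$, some $v\in V$ with $R^{-1}\le|v|\le R$ satisfies
\[
|F(A^kv)|\ge\exp\big(-C(\log N)^{9/10}\big)\qquad\textrm{for all }0\le k\le N .
\]
\end{theorem}

Our passage from entropy to dimension follows Shmerkin's study \cite{shmerkin} of overlapping measures in an integer base. There the total mass $\eta$ of the words with a given projection is supermultiplicative, and agrees with the mass of a ball up to a polynomial factor. As a result, one finite level already bounds the dimension. We use this principle directly: the term $s\log N$ above is our polynomial loss. The other device of \cite{shmerkin} is a \emph{barrier digit}, which decouples the two sides of a word and makes their contributions multiply.

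Our construction of frequencies has a loosely similar feature, which we also call a barrier. For a Salem number, a frequency $u\in\bbz[\beta]$ is coded by the sequence $u\beta^k\bmod 1$, and the Fourier transform is a product over this code. A barrier is a long stretch on which the code is close to zero. Such a barrier leaks, because the conjugates on the circle leave behind an oscillation of some amplitude $\varepsilon$. This is harmless for about $\varepsilon^{-2}$ steps. Within that time we place a second copy of the code, with the opposite sign, so that the two oscillations nearly cancel. The logarithm of the Fourier coefficient roughly doubles, while $\log(1/\varepsilon)$ is multiplied by a factor larger than two. Iterating gives Theorem \ref{theo:fourier}.

The use of traces to produce large Fourier coefficients goes back to Erd\H{o}s \cite{erdos} and Salem \cite{salem}. Lemma \ref{lemma:atoms} is a form of Garsia's separation estimate \cite{garsia62}, and Lemma \ref{lemma:riesz} uses the classical Riesz products \cite{zygmund}. We also recall an announcement, among the preprints released by OpenAI in 2026, that $\nu_\beta$ is \emph{singular} for the quartic Salem numbers and for one non-Pisot number of degree $31$. We have not been able to consult that text or to confirm this recollection. We therefore claim no priority for singularity, and our construction of frequencies may have features in common with it. Singularity does not by itself give a bound on dimension or entropy, and we know of no earlier proof of Theorems \ref{theo:salem} and \ref{theo:entropy}.

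\section{Auxiliary results}

Throughout, constants may depend on $\beta$, $\ma$ and $\mathbf p$. The first three lemmas concern entropy, and the remaining four concern frequencies.

For $w\in\ma^n$ put $\pi(w)=\sum_{j\le n}w_j\beta^{-j}$, and define $\pi$ on $\ma^{\mathbb N}$ in the same way. Let
\[
\eta(w)=\bbp(S_n=\pi(w)).
\]
The next lemma, with its proof, follows \cite{shmerkin}.

\begin{lemma}\label{lemma:onelevel}
If $|\beta|>1$, then $\dim\mu\le H_N/(N\log|\beta|)$ for every $N$.
\end{lemma}
\textit{Proof}. The value $\pi(ww')$ depends only on $\pi(w)$, $\pi(w')$ and the length of $w$. Hence
\begin{equation}\label{eq:super}
\eta(ww')\ge\eta(w)\eta(w').
\end{equation}
Let $D=2\max_{a\in\ma}|a|/(|\beta|-1)$, and write $\omega|n$ for the first $n$ digits of $\omega\in\ma^{\mathbb N}$. If $\pi(\omega'|n)=\pi(\omega|n)$, then $|\pi(\omega')-\pi(\omega)|\le D|\beta|^{-n}$. So, for closed balls,
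\[
\mu\big(B(\pi(\omega),D|\beta|^{-n})\big)\ge\eta(\omega|n).
\]
Take $n=kN$ and cut $\omega|n$ into blocks $w^1,\ldots,w^k$ of length $N$. By (\ref{eq:super}), $-\log\eta(\omega|n)\le\sum_{i\le k}-\log\eta(w^i)$. When $\omega$ is random, the summands are independent and identically distributed with mean $H_N$. The law of large numbers finishes the proof. $\blacksquare$

\medskip

Fix a tiling of $V$ by translates of a half-open parallelepiped, and normalize Lebesgue measure so that the tiles have volume $1$. The images of the tiles under $A^{-N}$ will be called \emph{$N$-cells}. They have volume $M^{-N}$.

\begin{lemma}\label{lemma:atoms}
There is $C$ such that, for each $N$-cell, at most $CN^s$ values of $S_N$ are mapped into it by $\iota$.
\end{lemma}
\textit{Proof}. Consider $u=\beta^NS_N=\sum_{j\le N}X_j\beta^{N-j}\in\bbz[\beta]$. If $\iota(S_N)$ lies in a given cell, then $\iota(u)$ lies in a given tile. Moreover $|\sigma(u)|=O(1)$ for $\sigma\in\Sigma_-$, and $|\sigma(u)|=O(N)$ for $\sigma\in\Sigma_0$. So $u$ belongs to a subset of $\mathbb Q(\beta)\otimes\bbr$ which can be covered by $O(N^s)$ unit balls. Since $\bbz[\beta]$ is a lattice in this space, each ball contains boundedly many of its points. $\blacksquare$

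\medskip

If a random vector $Y\in V$ has density $f$, write $\Ent(Y)=-\int f\log f$. Fix an integer $\ell$ with $\rho^{-\ell}\ge4$.

\begin{lemma}\label{lemma:riesz}
Let $\mathcal B\subset V$ be a ball and let $R\ge1$. There is $C$ such that, if $Y$ has a bounded density supported in $\mathcal B$ and $|v|\ge R^{-1}$, then for all $N$
\[
\Ent(Y)\le C-\frac1{4\ell}\sum_{k=0}^N|\varphi_k|^2,\qquad\textrm{where }\varphi_k=\bbe\,e(\langle A^kv,Y\rangle).
\]
\end{lemma}
\textit{Proof}. Let $K$ be a residue class modulo $\ell$ in $\{0,\ldots,N\}$ for which $\sum_{k\in K}|\varphi_k|^2\ge\ell^{-1}\sum_{k=0}^N|\varphi_k|^2$. Define
\[
g_k(y)=\tfrac12\,\mathrm{Re}\big(\overline{\varphi_k}\,e(\langle A^kv,y\rangle)\big),\qquad P=\prod_{k\in K}(1+g_k)>0 .
\]
We have $|g_k|\le|\varphi_k|/2\le1/2$, and $\log(1+t)\ge t-t^2$ for $|t|\le1/2$. Therefore
\begin{equation}\label{eq:logP}
\bbe\log P(Y)\ge\sum_{k\in K}\Big(\frac{|\varphi_k|^2}{2}-\frac{|\varphi_k|^2}{4}\Big)=\frac14\sum_{k\in K}|\varphi_k|^2 .
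\end{equation}

On expanding the product, $P-1$ becomes a linear combination of characters with frequencies $\sum_{k\in K}\epsilon_kA^kv$, where $\epsilon_k\in\{-1,0,1\}$ are not all zero. Look at a coordinate $\sigma$ with $|v_\sigma|\ge R^{-1}$. In that coordinate the moduli of the vectors $A^kv$, $k\in K$, increase by a factor of at least $4$ at each step. So every one of these frequencies has norm at least $2/(3R)$.

Choose an integrable function $W\ge0$ such that $W\ge1$ on $\mathcal B$ and $\int W(y)e(\langle\xi,y\rangle)\,dy=0$ whenever $|\xi|\ge1/(2R)$. For example, take a large multiple of the squared modulus of the Fourier transform of a nonnegative bump function with very small support. Then $\int_{\mathcal B}P\le\int WP=\int W$. If $f$ is the density of $Y$, Jensen's inequality gives
\[
\Ent(Y)+\bbe\log P(Y)=\bbe\log\frac{P(Y)}{f(Y)}\le\log\int_{\mathcal B}P\le\log\int W .
\]
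Combine this with (\ref{eq:logP}). $\blacksquare$

\medskip

For the rest of this section assume that $s=2$. Fix $\sigma_0\in\Sigma_0$ and write $\gamma=\sigma_0(\beta)=e(\theta)$. Since $\beta$ is not a root of unity, $\theta$ is irrational. For $u\in\bbz[\beta]$ and $k\in\bbz$ define the real numbers
\[
x_k(u)=\sum_{\sigma\in\Sigma_+}\sigma(u\beta^k),\qquad
y_k(u)=\sum_{\sigma\in\Sigma_-}\sigma(u\beta^k),\qquad
c_k(u)=2\,\mathrm{Re}\big(\sigma_0(u)\gamma^k\big).
\]
Their sum is the trace of $u\beta^k$, so
\begin{equation}\label{eq:trace}
x_k(u)+y_k(u)+c_k(u)\equiv0\pmod 1 .
\end{equation}
Note that $x_k(u)$ decays exponentially as $k\to-\infty$, that $y_k(u)$ decays exponentially as $k\to+\infty$, and that $|c_k(u)|\le2|\sigma_0(u)|$. Let $m(t)=\sum_{a\in\ma}p_ae(at)$. By independence of the digits,
\begin{equation}\label{eq:product}
F(A^k\iota(u))=\prod_{j<k}m(x_j(u)).
\end{equation}
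Thus $(x_j(u)\bmod1)_j$ is the code of $u$ mentioned in the introduction.

We have to keep this code away from the set $\mz$ of real zeros of $m$. This set is symmetric and $1$-periodic, is finite modulo $1$, and contains no integer. Put
\[
\Delta(t)=\min\{1,\mathrm{dist}(t,\mz)\},
\]
with $\Delta=1$ if $\mz$ is empty. The function $\Delta$ is even, $1$-periodic and $1$-Lipschitz, and $\Delta(0)>0$.

\begin{lemma}\label{lemma:seed}
There are $u_0\in\bbz[\beta]\setminus\{0\}$ and $\tau>0$ such that $\Delta(x_k(u_0))\ge2\tau$ and $\Delta(y_k(u_0))\ge2\tau$ for all $k\in\bbz$.
\end{lemma}
\textit{Proof}. Let $\Gamma$ be the subgroup of $\bbr/\bbz$ generated by $x_0(\bbz[\beta])$ and $y_0(\bbz[\beta])$. It is finitely generated, so the decreasing subgroups $j!\,\Gamma$ have trivial intersection. Hence there is an integer $q_0\ge1$ such that $q_0\Gamma$ misses the finite set $\mz/\bbz$.

Put $u_0=q_0(1-\beta^{L})$, where $L\ge1$ is chosen so that $2q_0|1-\gamma^L|\le\Delta(0)/4$. Then $u_0\ne0$, and all the numbers $x_k(u_0)$, $y_k(u_0)$ lie in $q_0\Gamma$ modulo $1$. So none of them belongs to $\mz$. Also $|c_k(u_0)|\le\Delta(0)/4$. By (\ref{eq:trace}) and the exponential decay, both $\|x_k(u_0)\|$ and $\|y_k(u_0)\|$ are at most $\Delta(0)/2$ for all but finitely many $k$. At these $k$ the value of $\Delta$ is at least $\Delta(0)/2$, and the lemma follows. $\blacksquare$

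\medskip

We now choose the lengths of the barriers. Given positive integers $L_1,L_2,\ldots$, write
\[
\Lambda_n=\sum_{i=1}^nL_i,\qquad\Pi_n=\prod_{i=1}^n|1-\gamma^{L_i}|,
\]
with $\Lambda_0=0$ and $\Pi_0=1$. What matters in the next lemma is that the exponent $11/5$ exceeds $2$.

\begin{lemma}\label{lemma:barriers}
There are positive integers $(L_n)_{n\ge1}$, with $L_1$ as large as we wish, and real numbers $(B_n)_{n\ge2}$ such that:
\begin{enumerate}
\item $L_{n+1}\ge3L_n$ for $n\ge1$;
\item $\Pi_1\le2\pi/L_1$ and $B_2\ge L_1$;
\item $\Pi_n\le B_n^{-1}$, $L_{n+1}\le B_n^2$ and $B_{n+1}\ge B_n^{11/5}$ for $n\ge2$.
\end{enumerate}
\end{lemma}
\textit{Proof}. We use the bound $|1-\gamma^L|\le2\pi\|L\theta\|$. Take a large $L_1$ with $\|L_1\theta\|\le1/L_1$, and put $L_2=3L_1$ and $B_2=L_1^2/120$. Then $\Pi_1\le2\pi/L_1$ and $\Pi_2\le12\pi^2/L_1^2\le B_2^{-1}$. Also $B_2\ge L_1$. The induction will maintain the extra condition
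\begin{equation}\label{eq:extra}
L_n\le B_n^{3/4},
\end{equation}
which holds for $n=2$ when $L_1$ is large.

Suppose that $L_n$ and $B=B_n$ have been chosen. By Dirichlet's theorem there is an integer $q$ with $1\le q\le B^2$ and $\|q\theta\|\le B^{-2}$.

If $q\ge3L_n$, put $L_{n+1}=q$ and $B_{n+1}=B^3/(2\pi)$. Then $\Pi_{n+1}\le B^{-1}\cdot2\pi B^{-2}=B_{n+1}^{-1}$, and $L_{n+1}\le B^2$.

If $q<3L_n$, put $j=\lceil3L_n/q\rceil$, $L_{n+1}=jq$ and $B_{n+1}=B^{9/4}/(6\pi)$. By (\ref{eq:extra}) we have $j\le3L_n\le3B^{3/4}$, so
\[
\Pi_{n+1}\le B^{-1}\cdot2\pi jB^{-2}\le B_{n+1}^{-1}.
\]
Moreover $3L_n\le L_{n+1}<6L_n\le6B^{3/4}$.

In both cases the inequalities $L_{n+1}\le B^2$, $L_{n+1}\le B_{n+1}^{3/4}$ and $B_{n+1}\ge B^{11/5}$ hold as soon as $B$ exceeds an absolute constant. This is guaranteed by $B\ge B_2\ge L_1$. $\blacksquare$

\medskip

With $u_0$ as in Lemma \ref{lemma:seed} and $(L_n)$ as in Lemma \ref{lemma:barriers}, define
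\[
u_n=u_0\prod_{i=1}^n(1-\beta^{-L_i})\in\bbz[\beta].
\]
Then
\begin{equation}\label{eq:recursion}
x_k(u_{n+1})=x_k(u_n)-x_{k-L_{n+1}}(u_n),
\end{equation}
and the same relation holds for $y_k$ and $c_k$. So the code of $u_{n+1}$ consists of two copies of the code of $u_n$, with opposite signs. Item 1 of Lemma \ref{lemma:barriers} gives $\Lambda_n\le L_{n+1}/2$, which separates the copies. With $b=2|\sigma_0(u_0)|$ we have
\begin{equation}\label{eq:leak}
|c_k(u_n)|\le b\,\Pi_n\qquad(k\in\bbz).
\end{equation}

Since the $L_i$ are distinct, for $\sigma\in\Sigma_+$
\begin{equation}\label{eq:size}
\prod_{j\ge1}(1-\rho^j)\le\frac{|\sigma(u_n)|}{|\sigma(u_0)|}\le\prod_{j\ge1}(1+\rho^j).
\end{equation}
For $\sigma\in\Sigma_-$, the same upper bound holds for $|\sigma(u_n\beta^{\Lambda_n})|/|\sigma(u_0)|$. Hence there is $C_0$, depending on $u_0$ but not on $n$ or on the sequence $(L_i)$, such that
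\begin{equation}\label{eq:tails}
|x_k(u_n)|\le C_0\rho^{|k|}\quad(k\le0),\qquad |y_k(u_n)|\le C_0\rho^{k-\Lambda_n}\quad(k\ge\Lambda_n).
\end{equation}

\begin{lemma}\label{lemma:avoid}
If $L_1$ is large enough, then $\Delta(x_k(u_n))\ge\tau$ for all $n\ge 0$ and $k\in\bbz$.
\end{lemma}
\textit{Proof}. Let $\tau_n=\inf_k\Delta(x_k(u_n))$, and put $L=L_{n+1}$. If $k\le3L/4$, then (\ref{eq:tails}) shows that the second term on the right of (\ref{eq:recursion}) has modulus at most $C_0\rho^{L/4}$. If $k>3L/4$, then $k-\Lambda_n\ge L/4$. In this case (\ref{eq:trace}), (\ref{eq:leak}) and (\ref{eq:tails}) show that the first term is within $C_0\rho^{L/4}+b\,\Pi_n$ of an integer. Therefore
\[
\tau_{n+1}\ge\tau_n-C_0\rho^{L_{n+1}/4}-b\,\Pi_n .
\]

We use this for $n\ge1$ only, because $\Pi_0$ is not small. For $n=0$ and $k\le3L_1/4$ we argue as before. For $n=0$ and $k>3L_1/4$ we apply (\ref{eq:trace}) to both terms of (\ref{eq:recursion}), and get
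\[
x_k(u_1)\equiv y_{k-L_1}(u_0)-y_k(u_0)-c_k(u_1)\pmod1 .
\]
Both conclusions of Lemma \ref{lemma:seed} together now give $\tau_1\ge2\tau-C_0\rho^{L_1/4}-b\,\Pi_1$. Summing, we obtain for all $n$
\[
\tau_n\ge2\tau-C_0\sum_{i\ge1}\rho^{L_i/4}-2b\sum_{i\ge1}\Pi_i .
\]
By Lemma \ref{lemma:barriers}, both series tend to $0$ as $L_1\to\infty$. $\blacksquare$

\medskip

We now fix the sequence $(L_n)$ once and for all, so that Lemma \ref{lemma:avoid} applies. The next lemma plays the part of multiplicativity across a barrier: each step does little more than double the sum of squares of the code.

\begin{lemma}\label{lemma:cost}
There is $C$ such that, for all $n\ge2$,
\[
\sum_{-\infty<k\le B_n}\|x_k(u_n)\|^2\le C\,2^n .
\]
\end{lemma}
\textit{Proof}. Let $U$ be the shift on real sequences, $(Ug)_k=g_{k-1}$. Define $f\in\ell^1(\bbz)$ by $f_k=x_k(u_0)$ for $k<0$ and $f_k=-y_k(u_0)$ for $k\ge0$. Put
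\[
f^{(n)}=\prod_{i=1}^n(I-U^{L_i})f .
\]
Define also $g^{(0)}=0$ and
\[
g^{(n+1)}_k=g^{(n)}_k-g^{(n)}_{k-L_{n+1}}-\mathbf 1_{\{\Lambda_n\le k<\Lambda_{n+1}\}}\,c_k(u_n).
\]
We claim that
\begin{equation}\label{eq:decomposition}
x_k(u_n)\equiv f^{(n)}_k+g^{(n)}_k-\mathbf 1_{\{k\ge\Lambda_n\}}\,c_k(u_n)\pmod1 .
\end{equation}
For $n=0$ this follows from (\ref{eq:trace}). The inductive step follows from (\ref{eq:recursion}) and the identity
\begin{align*}
&\mathbf 1_{\{k\ge\Lambda_n\}}\,c_k(u_n)-\mathbf 1_{\{k\ge\Lambda_{n+1}\}}\,c_{k-L_{n+1}}(u_n)\\
&\qquad=\mathbf 1_{\{\Lambda_n\le k<\Lambda_{n+1}\}}\,c_k(u_n)+\mathbf 1_{\{k\ge\Lambda_{n+1}\}}\,c_k(u_{n+1}).
\end{align*}

We bound the three terms of (\ref{eq:decomposition}) in $\ell^2$. The $2^n$ subset sums of $L_1,\ldots,L_n$ are distinct. So $f^{(n)}$ is the convolution of $f$ with a sequence having $2^n$ nonzero entries, each equal to $\pm1$. By Young's inequality,
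\[
\|f^{(n)}\|_{\ell^2}\le2^{n/2}\|f\|_{\ell^1}.
\]

By induction $g^{(n)}$ is supported in $[0,\Lambda_n)$. Since $L_{n+1}\ge\Lambda_n$, the sequences $g^{(n)}$ and $U^{L_{n+1}}g^{(n)}$ have disjoint supports. Together with (\ref{eq:leak}), this gives
\[
\|g^{(n+1)}\|_{\ell^2}\le\sqrt2\,\|g^{(n)}\|_{\ell^2}+b\,\Pi_n\sqrt{L_{n+1}} .
\]
For $n\ge2$ the last term is at most $b$, by item 3 of Lemma \ref{lemma:barriers}. Hence $\|g^{(n)}\|_{\ell^2}=O(2^{n/2})$.

Finally,
\[
\sum_{\Lambda_n\le k\le B_n}c_k(u_n)^2\le b^2B_n\Pi_n^2\le b^2 .
\]
The lemma follows from (\ref{eq:decomposition}) and the triangle inequality. $\blacksquare$

\section{Proof of the main results}

\textbf{Proof of Proposition \ref{prop:inequality}}. Let $J$ be the $N$-cell containing $\iota(S_N)$. Given the digits, choose $Y$ uniformly in $J$. Since cells have volume $M^{-N}$, we have $H(J)=\Ent(Y)+N\log M$. By Lemma \ref{lemma:atoms},
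\begin{equation}\label{eq:HN}
H_N=H(J)+H(S_N\,|\,J)\le\Ent(Y)+N\log M+s\log N+O(1).
\end{equation}

The vectors $A^N(Y-\iota(S_N))$ and $A^N(X-\iota(S_N))$ are bounded independently of $N$ and of the digits. Thus $|A^N(Y-X)|=O(1)$, and in particular $Y$ lies in a ball $\mathcal B$ which does not depend on $N$. For $0\le k\le N$ and $|v|\le R$,
\[
|\langle A^kv,Y-X\rangle|=|\langle A^{k-N}v,A^N(Y-X)\rangle|=O(R\rho^{N-k}).
\]
So the coefficients $\varphi_k$ of Lemma \ref{lemma:riesz} satisfy $|\varphi_k-F(A^kv)|=O(R\rho^{N-k})$. All these numbers have modulus at most $1$, and therefore
\[
\sum_{k=0}^N|\varphi_k|^2\ge\sum_{k=0}^N|F(A^kv)|^2-O(R).
\]
Lemma \ref{lemma:riesz} and (\ref{eq:HN}) now give the proposition, with $c=1/(4\ell)$. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{theo:fourier}}. We have
\[
|m(t)|^2=\sum_{a,a'\in\ma}p_ap_{a'}\cos\big(2\pi(a-a')t\big)\ge1-O(\|t\|^2).
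\]
Also, $|m|$ is bounded away from zero on the set where $\Delta\ge\tau$. Hence there is $C_1$ such that
\begin{equation}\label{eq:gauss}
|m(t)|\ge\exp(-C_1\|t\|^2)\qquad\textrm{whenever }\Delta(t)\ge\tau .
\end{equation}

For $n\ge2$ take $N=\lfloor B_n\rfloor$ and $v=\iota(u_n)$. By (\ref{eq:size}), there is $R$ independent of $n$ with $R^{-1}\le|v|\le R$. By (\ref{eq:product}), (\ref{eq:gauss}) and Lemmas \ref{lemma:avoid} and \ref{lemma:cost}, for all $k\le N$ we have
\[
|F(A^kv)|\ge\exp\Big(-C_1\sum_{j\le N}\|x_j(u_n)\|^2\Big)\ge\exp(-C_2\,2^n),
\]
with $C_2$ independent of $n$. On the other hand, $\log B_n\ge(11/5)^{n-2}\log B_2$. Since $(11/5)^{9/10}>2$, it follows that $2^n=O\big((\log N)^{9/10}\big)$. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{theo:entropy}}. Apply Proposition \ref{prop:inequality} to the vectors given by Theorem \ref{theo:fourier}. There are constants $c,C>0$ such that, for infinitely many $N$,
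\[
H_N-N\log M\le2\log N+C-cN\exp\big(-C(\log N)^{9/10}\big).
\]
The right-hand side tends to $-\infty$. Hence $H_N<N\log M$ for some $N$, and so $h<\log M$. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{theo:salem}}. The conjugates of a quartic Salem number are $\beta$, $\beta^{-1}$ and two numbers on the unit circle. So $s=2$ and $M=\beta$. Lemma \ref{lemma:onelevel} and Theorem \ref{theo:entropy} give
\[
\dim\mu\le\frac{h}{\log\beta}<1 .
\]
In terms of $z=x+x^{-1}$, the two polynomials in the statement become $z^2-z-3$ and $z^2-2z-1$. Each of these is irreducible, with one root in $(2,5/2)$ and the other in $(-2,2)$. So they define quartic Salem numbers in $(1,2)$. $\blacksquare$

\section{Examples and applications}

A convolution of two of our measures with the same base is again such a measure, whose digit is the sum of two independent digits. Theorem \ref{theo:salem} therefore shows that repeated convolution never restores full dimension.

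\begin{corollary}
If $\beta\in(1,2)$ is a quartic Salem number, then the $k$-fold convolution of $\nu_\beta$ has dimension less than one for every $k\ge1$. The same is true of every biased Bernoulli convolution with this parameter.
\end{corollary}

Theorem \ref{theo:entropy} also applies in the plane.

\begin{corollary}
Let $\beta$ be a root of $x^6+2x^4-x^3+2x^2+1$ with $|\beta|>1$. The law of $\sum_{j\ge1}\pm\beta^{-j}$ in $\mathbb C$ has dimension less than $2$, although its similarity dimension $\log2/\log|\beta|$ is greater than $2$.
\end{corollary}
\textit{Proof}. In terms of $z=x+x^{-1}$ the polynomial becomes $z^3-z-1$, which is irreducible. Its only real root lies in $(-2,2)$, and gives two non-real roots $x$ on the unit circle. It follows that the sextic is irreducible. The two non-real values of $z$ give the remaining roots $\beta^{\pm1}$ and $\overline\beta^{\,\pm1}$, where $|\beta|=1.339\ldots<\sqrt2$. Thus $s=2$ and $M=|\beta|^2$. By Lemma \ref{lemma:onelevel} and Theorem \ref{theo:entropy}, the dimension is at most $h/\log|\beta|<2$. $\blacksquare$

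\medskip

We turn to the multifractal structure. The $L^q$-spectrum of $\nu_\beta$ is the concave function
\[
T(q)=\liminf_{r\to0}\frac{\log\sup\sum_i\nu_\beta(B(x_i,r))^q}{\log r},
\]
where the supremum is over families of disjoint balls centred in the support. Feng \cite[Theorem 1.1]{feng} proved the following for every Salem number $\beta\in(1,2)$. If $\alpha\in[T'(+\infty),T'(0+)]$, then the set of points of local dimension $\alpha$ is nonempty and has Hausdorff dimension $\inf_q(\alpha q-T(q))$. In general it is not known whether this interval is more than a point.

\begin{corollary}
If $\beta\in(1,2)$ is a quartic Salem number, then
\[
T'(1-)<1<T'(0+).
\]
Consequently every $\alpha$ in some neighbourhood of $1$ is a local dimension of $\nu_\beta$, and the multifractal formalism holds there.
\end{corollary}
\textit{Proof}. Fix $N$ with $H_N<N\log\beta$. For $0<q<1$ let $Z_n(q)=\sum_t\bbp(S_n=t)^q$. Since $t\mapsto t^q$ is subadditive, $Z_{kN}(q)\le Z_N(q)^k$.

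Suppose that $\beta^{-(k+1)N}<r\le\beta^{-kN}$. The mass of a ball of radius $r$ is at most the total mass of the atoms of $S_{kN}$ within distance $O(r)$ of its centre. In a disjoint family of balls, each atom is used a bounded number of times. So the sums in the definition of $T$ are $O(Z_N(q)^k)$, with a constant independent of $k$. Hence
\[
T(q)\ge-\frac{\log Z_N(q)}{N\log\beta}.
\]
The right-hand side vanishes at $q=1$, where its derivative is $H_N/(N\log\beta)<1$. Thus $T(q)>q-1$ for some $q\in(0,1)$. We have $T(1)=0$, and $T(0)=-1$ because the support is an interval. The two inequalities now follow from concavity, and the last assertion from Feng's theorem. $\blacksquare$

\section{Remarks and open questions}

\begin{enumerate}
\item
The argument does not reach Salem numbers of degree six or more. With $s$ conjugates on the circle, a barrier of length $L\le\varepsilon^{-2}$ has to align $s/2$ angles at once. Dirichlet's theorem then guarantees only that the amplitude $\varepsilon$ falls to about $\varepsilon^{1+4/s}$, while the sum in Lemma \ref{lemma:cost} doubles. The exponent $1+4/s$ exceeds $2$ for $s=2$, equals $2$ for $s=4$, and is smaller afterwards. We do not know whether the dimension drops in higher degree.

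\item
Proposition \ref{prop:inequality} does give a test in every degree. If $\beta$ is any Salem number and $\dim\mu=1$, then Lemma \ref{lemma:onelevel} gives $H_N\ge N\log\beta$ for all $N$. Therefore
\[
\sup_{1\le\xi\le\beta}\ \sum_{k=0}^N|\widehat\mu(\xi\beta^k)|^2=O(\log N).
\]
Any violation of this bound proves a dimension drop.

\item
We have not tried to estimate $1-\dim\nu_\beta$. The level $N$ at which our proof detects the drop is enormous, so the resulting bound would be very small. It would be interesting to know the true size of the drop for the two parameters in Theorem \ref{theo:salem}.

\item
Are there infinitely many non-Pisot $\beta\in(1,2)$ with $\dim\nu_\beta<1$?
\end{enumerate}

\end{document}
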